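# The holonomy algebras of pseudo-Riemannian manifolds of index two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the holonomy algebras of pseudo-Riemannian manifolds of signature $(2,n)$ for all $n$, with no assumption on the curvature or on parallel structures. We prove that every Berger subalgebra of $\mathfrak{so}(2,n)$ is a holonomy algebra. This also corrects the existing classification in the Lorentz–Kähler case.

## 1. Introduction

By Wu's theorem [18], the classification of holonomy algebras reduces to the *weakly irreducible* ones, which preserve no proper nonzero nondegenerate subspace. In Riemannian signature the answer is Berger's list [4]. In Lorentzian signature it is due to Bérard-Bergery and Ikemakhen [2], Leistner [16] and Galaev [10]. The next signature, $(2,n)$, has remained open (see the introduction of [13]). The best previous results cover:

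- irreducible algebras [4, 6, 8], and signature $(2,2)$ [3];
- weakly irreducible algebras that preserve a null plane and satisfy an extra condition [14], with related results for a fixed null vector in [1];
- symmetric spaces [15], Einstein metrics that are not Ricci-flat [12], and Kähler metrics [13];
- a family of examples depending on an arbitrary subalgebra of $\mathfrak{so}(n-2)$ [11], which was taken as evidence that a general description is out of reach.

We solve the general problem. We start from the method of Bezvitnaya's work on pseudo-hyper-Kähler manifolds of index 4 [5], which has roots in [2] and in Galaev's work. One places the algebra in a graded parabolic algebra and attaches to it a real subspace $L$ of the degree-one part. The Bianchi identity then decides which elements of degree zero can accompany $L$. In index two we express this constraint by one quadratic map, so no normal form for $L$ is needed.

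### Notation

Let $V=\mathbb R^{2,n}$ with $n\ge2$. Identify $\mathfrak{so}(V)=\Lambda^2V$ by $(u\wedge v)w=\langle u,w\rangle v-\langle v,w\rangle u$.

A *null plane* is a totally isotropic plane $P$. Given one, write $V=P\oplus E\oplus Q$, where $Q$ is a null plane and $E=(P\oplus Q)^\perp\cong P^\perp/P$ is Euclidean. Take dual bases $p_1,p_2$ of $P$ and $q_1,q_2$ of $Q$. The stabilizer of $P$ is
$$\mathfrak{gl}(P)\oplus\mathfrak{so}(E)\oplus (P\wedge E)\oplus\mathbb Rz,\qquad \mathfrak{gl}(P)=P\wedge Q,\quad z=p_1\wedge p_2 .$$
The *parts* of an element are its components in this sum. For a subspace $L\subset P\wedge E$ put
$$\beta(p_1\wedge x_1+p_2\wedge x_2)=x_1\wedge x_2,\qquad \mathfrak b(L)=\operatorname{span}\beta(L)\subset\mathfrak{so}(E).$$

### The algebras

Let $V=U\oplus F_1\oplus\dots\oplus F_d$ be an orthogonal decomposition with $d\ge0$ and $\dim F_i\ge2$. Let $\mathfrak s\subset\mathfrak{so}(U)$ be a subalgebra. For each $i\le d$ choose:

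- an irreducible $\mathfrak h_i\subset\mathfrak{so}(F_i)$ that is a Riemannian holonomy algebra or is $\mathfrak{so}(1,k)$, $k\ge2$;
- a linear form $\lambda_i$ on $\mathfrak h_i$ vanishing on $[\mathfrak h_i,\mathfrak h_i]$;
- a nonzero null vector $\ell_i\in U$ and a vector $w_i\in U$, with $w_i=0$ if $\lambda_i=0$.

Put $\eta_i=\ell_i\wedge w_i$ and $\mathfrak t=\mathfrak s+\operatorname{span}\{\eta_i\}$. Require
$$\langle\ell_i,\ell_j\rangle=0,\qquad \mathfrak t\,\ell_i\subset\mathbb R\ell_i,\qquad[\mathfrak t,\mathfrak t]\subset\mathfrak s .$$
Then
$$\mathfrak g=\mathfrak s\oplus\bigoplus_{i=1}^d\Big(\{B+\lambda_i(B)\eta_i: B\in\mathfrak h_i\}\oplus\ell_i\wedge F_i\Big)$$
is a Lie algebra. We call it a *wave extension* of the *core* $\mathfrak s$.

We need three types, which may overlap. In types I and II the core is spanned by nonzero bivectors $\ell_j\wedge w_j\in\Lambda^2U$, $d<j\le d'$, and the conditions concern all indices $1\le j\le d'$.

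**Type I.** All $\ell_j$ equal one null vector $\ell$.

**Type II.** For some null plane $P\subset U$, all $\ell_j$ lie in $P$ and all $w_j$ lie in $P^\perp$. Moreover $\langle w_j,w_k\rangle=0$ whenever $\ell_j\wedge\ell_k\ne0$.

**Type III.** The core preserves a null plane $P\subset U$ that contains all $\ell_i$. Writing $U=P\oplus E_U\oplus Q$, we have
$$z\in\mathfrak s,\qquad \operatorname{pr}_{\mathfrak{so}(E_U)}\mathfrak s\subset\mathfrak b(L),\quad\text{where } L=\mathfrak s\cap(P\wedge E_U).$$

### Results

**Theorem 1.** *A weakly irreducible subalgebra of $\mathfrak{so}(2,n)$ is a holonomy algebra if and only if it is conjugate to one of the following.*

1. *One of the irreducible algebras: $\mathfrak{so}(2,n)$; $\mathfrak u(1,m)$ with $n=2m$; $\mathfrak{su}(1,m)$ or $\mathfrak u(1)\oplus\mathfrak{so}(1,m)$ with $n=2m\ge4$; $\mathfrak{so}(1,2)\subset\mathfrak{so}(2,3)$.*
2. *For $n=2$, one of $\mathfrak{gl}(1,\mathbb C)$, $\mathfrak{sl}(2,\mathbb R)$, $\mathfrak{gl}(2,\mathbb R)$, acting on $P\oplus P^*$.*
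3. *A wave extension of type I, II or III.*

*Every algebra in item 3, weakly irreducible or not, is the holonomy algebra of a real-analytic metric on a ball.*

Proposition 9 says which algebras in item 3 are weakly irreducible.

A *Berger algebra* is one spanned by the values of its algebraic curvature tensors. Holonomy algebras are Berger algebras by the Ambrose–Singer theorem. In index two the converse holds.

**Theorem 2.** *Every Berger subalgebra of $\mathfrak{so}(2,n)$ is a holonomy algebra.*

This contradicts the assertion in [13] that some Berger subalgebras of $\mathfrak u(1,m)$ are not holonomy algebras. Section 8 gives an explicit Kähler metric whose holonomy is missing from the list in [13].

The cores of type III correspond to triples $(\mathfrak k,L,c)$. Here $\mathfrak k\subset\mathfrak{gl}(2,\mathbb R)\oplus\mathfrak{so}(E_U)$ is a subalgebra, $L\subset\mathbb R^2\otimes E_U$ is a submodule, and $c:\mathfrak k\to(\mathbb R^2\otimes E_U)/L$ is a cocycle. The only constraint is $\operatorname{pr}_{\mathfrak{so}(E_U)}\mathfrak k\subset\mathfrak b(L)$. The index-two examples of [11] have $L=\mathbb R^2\otimes E_U$. For $\mathfrak k=0$ every $L$ occurs, so a dimension count shows that continuous parameters are unavoidable for large $n$.

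## 2. Preliminaries

Let $K(\mathfrak g)$ be the space of maps $R:\Lambda^2V\to\mathfrak g$ satisfying the first Bianchi identity. Let $\mathfrak g^\circ$ be the span of their values, so that $\mathfrak g$ is Berger when $\mathfrak g^\circ=\mathfrak g$. By pair symmetry, $R$ is an element $\sum\kappa_k\xi_k^2$ of $S^2\mathfrak g$, with
$$R(v,v')=\sum\kappa_k\langle\xi_kv,v'\rangle\xi_k .$$
The Bianchi identity then reads
$$\sum\kappa_k\,\xi_k\wedge\xi_k=0\quad\text{in }\Lambda^4V.\tag{1}$$
If $\mathfrak g$ preserves an orthogonal decomposition $V=\bigoplus V_a$, we have the standard splitting
$$K(\mathfrak g)=\bigoplus K(\mathfrak g\cap\mathfrak{so}(V_a)).\tag{2}$$

A *weak curvature tensor* of $\mathfrak h\subset\mathfrak{so}(F)$ is a linear map $\Pi:F\to\mathfrak h$ such that the cyclic sum of $\langle\Pi(x)x',x''\rangle$ vanishes. An example is $x\mapsto R(x,v)$ for $R\in K(\mathfrak h)$.

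We use the following known results.

**(L)** (Leistner [16].) If $F$ is Euclidean and $\mathfrak h\subset\mathfrak{so}(F)$ is spanned by the values of its weak curvature tensors, then $\mathfrak h$ is a Riemannian holonomy algebra.

**(DO)** (Di Scala–Olmos [9].) The only irreducible subalgebra of $\mathfrak{so}(1,k)$, $k\ge2$, is $\mathfrak{so}(1,k)$.

**(DL)** (Di Scala–Leistner [8].) The irreducible subalgebras of $\mathfrak{so}(2,n)$ are those in item 1 of Theorem 1.

**(H)** (Chevalley, Mostow [7, 17].) The algebraic hull $\hat{\mathfrak g}$ of $\mathfrak g$ has the same invariant subspaces as $\mathfrak g$, and
$$[\hat{\mathfrak g},\hat{\mathfrak g}]\subset\mathfrak g,\qquad\hat{\mathfrak g}=\mathfrak r\ltimes\mathfrak m .$$
Here $\mathfrak m$ is an ideal of nilpotent endomorphisms. The subalgebra $\mathfrak r$ is algebraic and acts completely reducibly on $V$ and on its tensor powers. Being algebraic, $\mathfrak r$ contains the hyperbolic part, in the real Jordan decomposition, of each of its elements.

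By Engel's theorem, $\mathfrak m$ acts trivially on every irreducible subquotient of $V$. If $\mathfrak g$ preserves a totally isotropic subspace $P$, complete reducibility gives an $\mathfrak r$-invariant decomposition $V=P\oplus E\oplus Q$ with $E=(P\oplus Q)^\perp$. We make $Q$ isotropic by replacing each $q\in Q$ with $q-\frac12\pi q$, where $\pi:Q\to P$ is defined by $\langle\pi q,q'\rangle=\langle q,q'\rangle$.

## 3. Recognizing wave extensions

**Lemma 3.** *Let $V=U\oplus F_1\oplus\dots\oplus F_d$ be orthogonal with $\dim F_i\ge2$, and let $\ell_i\in U$ be mutually orthogonal nonzero null vectors. Suppose that*
$$\mathfrak g=\mathfrak g_0\oplus\bigoplus\ell_i\wedge F_i,\qquad\mathfrak g_0\subset\mathfrak{so}(U)\oplus\bigoplus\mathfrak{so}(F_i),$$
*is a Berger algebra, and that $\mathfrak g_0$ acts irreducibly on each $F_i$. Then $\mathfrak g$ is a wave extension of $\mathfrak s=\mathfrak g\cap\mathfrak{so}(U)$ with these $F_i$ and $\ell_i$, and*
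$$\mathfrak s=\mathfrak s^\circ+\sum_i\mathfrak s\cap(\ell_i\wedge U).\tag{3}$$

*Proof.* The sign changes of the $F_i$ preserve $\mathfrak g$, and every element of $S^2(\ell_i\wedge F_i)$ satisfies (1). Hence the components $R_0\in S^2\mathfrak g_0$ and $R_i\in(\ell_i\wedge F_i)\cdot\mathfrak g_0$ of any $R\in K(\mathfrak g)$ are curvature tensors. The other components take values in $\bigoplus\ell_i\wedge F_i$. By (2), $R_0$ is a sum of curvature tensors of $\mathfrak s$ and of the algebras $\mathfrak g\cap\mathfrak{so}(F_i)$.

Take a basis $e_k$ of $F_i$ and write
$$R_i=\sum_k(\ell_i\wedge e_k)\cdot(B_k+C_k),\qquad B_k\in\mathfrak{so}(F_i),\quad C_k\in\mathfrak{so}(F_i^\perp).$$
Equation (1) gives $\sum e_k\wedge B_k=0$ and $\ell_i\wedge C_k=0$. The first equation says that $x\mapsto\sum\langle e_k,x\rangle B_k$ is a weak curvature tensor. The second gives $C_k\in\ell_i\wedge U$, since $C_k$ preserves $U$.

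As $\mathfrak g$ is Berger, it follows that
$$\mathfrak g_0=\mathfrak s^\circ+\sum\mathfrak g_i,\qquad\mathfrak g_i=\mathfrak g\cap\big(\mathfrak{so}(F_i)\oplus\ell_i\wedge U\big).$$
It also follows that the projection $\mathfrak h_i$ of $\mathfrak g_0$ to $\mathfrak{so}(F_i)$ is spanned by values of its weak curvature tensors. The space $F_i$ has index at most one, so (L) and (DO) show that $\mathfrak h_i$ is of the required kind.

The Lie algebra $\ell_i\wedge U$ is solvable. So a Levi subalgebra of $\mathfrak g_i$ projects trivially to it, and $[\mathfrak h_i,\mathfrak h_i]\subset\mathfrak g_i$. By Schur's lemma the centre of $\mathfrak h_i$ has dimension at most one. Therefore
$$\mathfrak g_i=\{B+\lambda_i(B)\eta_i:B\in\mathfrak h_i\}\oplus\big(\mathfrak s\cap(\ell_i\wedge U)\big)$$
for suitable $\lambda_i$ and $\eta_i=\ell_i\wedge w_i$. This gives the form of $\mathfrak g$, and (3). The conditions on $\mathfrak t$ hold because $\mathfrak g$ is closed under brackets. ∎

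In Sections 4 and 5, $\mathfrak g$ is a weakly irreducible Berger algebra that is not irreducible. We show that it belongs to item 2 or 3 of Theorem 1. A proper nonzero invariant subspace $S$ is degenerate, so $S\cap S^\perp$ is an invariant null line or null plane.

## 4. No invariant null plane

Suppose that $\mathfrak g$ preserves a null line $\mathbb R\ell$ but no null plane. Take an $\mathfrak r$-invariant decomposition $V=\mathbb R\ell\oplus W\oplus\mathbb Rq$ as in Section 2.

The Lorentzian module $W\cong\ell^\perp/\mathbb R\ell$ has no invariant null line, so all its submodules are nondegenerate. Hence $W=W_0\oplus F_1\oplus\dots\oplus F_d$ orthogonally, with $W_0$ trivial and each $F_i$ irreducible of dimension at least two.

It follows that $\mathfrak m$ acts trivially on $\ell$ and on $\ell^\perp/\mathbb R\ell$. So $\mathfrak m=\ell\wedge T$ for a submodule $T\subset W$. The nondegenerate subspace $T^\perp\cap W$ of $V$ is preserved by $\mathfrak r$ and killed by $\mathfrak m$, so it is zero.

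Thus $\mathfrak m=\ell\wedge W$, and $\ell\wedge F_i=[\mathfrak r,\ell\wedge F_i]\subset\mathfrak g$. Lemma 3 applies with $U=\mathbb R\ell\oplus W_0\oplus\mathbb Rq$, and $\mathfrak s\subset\ell\wedge U$. So $\mathfrak g$ has type I.

## 5. An invariant null plane

Now let $\mathfrak g$ preserve a null plane $P$. **If $\mathfrak g$ contains $\Lambda^2P'$ for some invariant null plane $P'$, we take $P$ to be such a plane.**

Fix an $\mathfrak r$-invariant decomposition $V=P\oplus E\oplus Q$. Put
$$\mathfrak n=(P\wedge E)\oplus\mathbb Rz,\qquad L=\mathfrak g\cap(P\wedge E),\qquad\mathfrak h=\operatorname{pr}_{\mathfrak{so}(E)}\mathfrak g,$$
and let $\delta$ be the identity of $\mathfrak{gl}(P)$. We have $\mathfrak r\subset\mathfrak{gl}(P)\oplus\mathfrak{so}(E)$. We also have $\mathfrak m\subset\mathfrak{gl}(P)\oplus\mathfrak n$, because $\mathfrak{so}(E)$ contains no nonzero nilpotent endomorphism. The bracket of $\mathfrak n$ is
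$$[p\wedge x,p'\wedge x']=\langle x,x'\rangle\,p\wedge p'\qquad(p,p'\in P,\ x,x'\in P^\perp).\tag{4}$$

### 5.1. General structure

**Lemma 4.** *Let $R\in K(\mathfrak g)$, $p\in P$, $x\in P^\perp$ and $v\in V$.*

*(a) $R(p,v)x=R(x,v)p$. In particular, $R(p,v)$ has zero $\mathfrak{so}(E)$-part.*

*(b) Let $A(v)$ be the $\mathfrak{gl}(P)$-part of $R(x,v)$. It vanishes for $v\in P^\perp$. If all $A(v)$ are multiples of one invertible element, then $A=0$. If all $A(v)$ are diagonal, then $A(q_a)\in\mathbb R\,p_a\wedge q_a$.*

*(c) The $\mathfrak{so}(E)$-part of $R(\cdot,v)|_E$ is a weak curvature tensor.*

*(d) If $z\notin\mathfrak g$, the elements $R(x,v)$ with $x\in P^\perp$, $v\in V$ span the image of $R$.*

*Proof.* Pair symmetry gives $R(p,x)=0$, and the Bianchi identity then gives (a).

The Bianchi identity also gives $A(v)v'=A(v')v$ in the plane $V/P^\perp\cong P^*$. This implies (b).

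Part (c) follows from $\langle R(x,v)x',x''\rangle=\langle R(x',x'')x,v\rangle$.

If $z\notin\mathfrak g$, some bivector is orthogonal to $\mathfrak g$ but not to $z$. It is killed by $R$ and has a nonzero $q_1\wedge q_2$-coefficient. This gives (d). ∎

Let $\mathfrak r_P$ and $\mathfrak r_E$ be the projections of $\mathfrak r$ to $\mathfrak{gl}(P)$ and $\mathfrak{so}(E)$.

**Lemma 5.** *One of the following holds.*

*(A) $\mathfrak r=\mathfrak r_P\oplus\mathfrak r_E$.*

*(B) $\mathfrak r_P=\mathbb R\delta\oplus\mathbb RJ$ for a complex structure $J$ on $P$, and $\mathfrak m=L\oplus(\mathfrak g\cap\mathbb Rz)$.*

*(C) $\mathfrak r_P$ is spanned by one invertible element, and $\mathfrak m\subset\mathfrak n$.*

*If $P$ is reducible, then (A) holds and $\mathfrak r_P$ is diagonal in some basis.*

*Proof.* The completely reducible algebra $\mathfrak r_P$ is diagonalizable over $\mathbb R$, or contains $\mathfrak{sl}(P)$, or is irreducible and lies in some $\mathbb R\delta\oplus\mathbb RJ$.

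In the first case, the hyperbolic part of an element of $\mathfrak r$ is its $\mathfrak{gl}(P)$-part, which gives (A). In the second case $\mathfrak{sl}(P)\subset\mathfrak r$, since $\mathfrak{so}(E)$ is compact. The same argument, applied to elements with scalar $\mathfrak{gl}(P)$-part, again gives (A).

In the third case $\mathfrak m$ kills $P$, so $\mathfrak m\subset\mathfrak n$. If $\dim\mathfrak r_P=1$ we have (C). Otherwise, taking a hyperbolic part shows $\delta\in\mathfrak r$. Since $\delta$ acts on $P\wedge E$ by $1$ and on $z$ by $2$, the ideal $\mathfrak m=[\delta,\mathfrak m]$ lies in $\mathfrak g$ and is graded. This is (B). ∎

Let $\mathfrak k$ be the span of the $\mathfrak{so}(E)$-parts of all $R(x,v)$ with $R\in K(\mathfrak g)$, $x\in P^\perp$, $v\in V$. It is an ideal of $\mathfrak h$, because $K(\mathfrak g)$ and $P^\perp$ are $\mathfrak g$-modules. By Lemma 4 and (L), it is a Riemannian holonomy algebra. Its de Rham decomposition is
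$$\mathfrak k=\bigoplus_{i\ge1}\mathfrak k_i,\qquad E=E_0\oplus\bigoplus_{i\ge1}E_i,$$
with $0\neq\mathfrak k_i\subset\mathfrak{so}(E_i)$ irreducible. The $E_i$ are the isotypic components of the ideal $\mathfrak k$, so $\mathfrak h$ preserves them. By the cyclic identity, a weak curvature tensor of $\mathfrak k$ kills $E_0$ and maps $E_i$ into $\mathfrak k_i$. So $\mathfrak k_i$ is spanned by the $\mathfrak{so}(E)$-parts of the $R(x,v)$ with $x\in E_i$.

**Lemma 6.** *For each $i\ge1$, at least one of the following holds.*

*(i) $z\in\mathfrak g$ and $\mathfrak k_i\subset\mathfrak b(L)$.*

*(ii) For some invariant line $\mathbb R\ell_i\subset P$, the projection of $\mathfrak g$ to $P\wedge E_i$ equals $\ell_i\wedge E_i$ and lies in $\mathfrak g$.*

*Proof.* We first show that (i) holds if $L$ contains a nonzero $\mathfrak k_i$-submodule $M\subset P\wedge E_i$ that is not of the form $\ell\wedge E_i$. This is clear if $M=P\wedge E_i$. Otherwise Schur's lemma gives
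$$M=\{p_1\wedge x+p_2\wedge(ax+bIx):x\in E_i\},\qquad b\ne0,$$
where $I$ is an orthogonal complex structure commuting with $\mathfrak k_i$. Then $\mathfrak b(M)=\operatorname{span}\{x\wedge Ix\}=\mathfrak u(E_i,I)\supset\mathfrak k_i$. Also $[M,M]=\mathbb Rz$ by (4).

Suppose $\mathfrak k_i\subset\mathfrak r$. Then $M=[\mathfrak k_i,\mathfrak m]$ lies in $\mathfrak g$ and is the projection of $\mathfrak m$, hence of $\mathfrak g$, to $P\wedge E_i$. It is nonzero, since otherwise $\mathfrak g$ would preserve $E_i$. If $M=\ell_i\wedge E_i$, bracketing with $\mathfrak g$ shows that $\mathbb R\ell_i$ is invariant, and (ii) holds. Otherwise (i) holds.

Suppose $\mathfrak k_i\not\subset\mathfrak r$. Then (A) fails, so $\mathfrak m\subset\mathfrak n$. An element of $\mathfrak g$ with zero $\mathfrak{gl}(P)$-part therefore has its $\mathfrak{so}(E)$-part in $\mathfrak r$. Hence some $R(x_0,v)$ with $x_0\in E_i$ has nonzero $\mathfrak{gl}(P)$-part. By Lemma 4(b) we are in case (B).

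Let $J$ act on the first factor of $P\wedge E$. The space $L\cap JL$ is invariant under $\mathfrak r$, $\delta$ and $J$, hence under $\mathfrak h$. For $p\in P$, let $X_p\in L$ be the $P\wedge E$-part of $R(p,v)$. Lemma 4(a) gives $X_px=R(x,v)p$ for $x\in E$. Thus $X_{Jp}=JX_p$, and $X_px_0\ne0$ for some $p$. So $L\cap JL$ has nonzero projection to $P\wedge E_i$. Then $M=[\mathfrak k_i,L\cap JL]\subset L$ is nonzero and $J$-invariant, and (i) holds. ∎

Number the $E_i$ so that (ii) holds exactly for $1\le i\le d$. Apply Lemma 3 with $F_i=E_i$ for $i\le d$. It shows that **$\mathfrak g$ is a wave extension of $\mathfrak s=\mathfrak g\cap\mathfrak{so}(U)$, with all $\ell_i\in P\subset U$.** It remains to determine the type.

### 5.2. The case $z\in\mathfrak g$

**Lemma 7.** *If $z\in\mathfrak g$ and $R\in K(\mathfrak g)$, the $\mathfrak{so}(E)$-part $B$ of $R(q_1,q_2)$ lies in $\mathfrak b(L)$.*

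*Proof.* Write $R=\sum\kappa_k\xi_k^2$ with $\xi_k=A_k+B_k+X_k+c_kz\in\mathfrak g$. The $z\wedge\Lambda^2E$-component of $\xi_k\wedge\xi_k$ is $2z\wedge(c_kB_k-\beta(X_k))$, and $\langle\xi_kq_1,q_2\rangle=c_k$. So (1) gives
$$B=\sum\kappa_k\beta(X_k).$$

Let $\mathfrak c=\mathfrak r\cap\mathfrak{so}(E)$, an ideal of $\mathfrak r$. Let $E'\subset E$ be its fixed space and $E''$ the orthogonal complement of $E'$ in $E$. Write $X_k=X_k'+X_k''$ accordingly. Since $B$ preserves $E'$ and $E''$,
$$B|_{E'}=\sum\kappa_k\beta(X_k'),\qquad B|_{E''}=\sum\kappa_k\beta(X_k'').$$
The projection of $\mathfrak m$ to $P\wedge E''$ is $[\mathfrak c,\mathfrak m]\subset L$. So $X_k''\in L$, and $B|_{E''}\in\mathfrak b(L)$.

In case (A) we have $B|_{E'}=0$. In case (B) we have $X_k\in L$, hence $X_k'\in L$.

In case (C), Lemma 4(b) shows that $R(x,q)$ has zero $\mathfrak{gl}(P)$-part for $x\in E$, $q\in Q$. Its $\mathfrak{so}(E)$-part is therefore a weak curvature tensor in $x$ with values in $\mathfrak c$, and so vanishes for $x\in E'$. For such $x$, the $P\wedge E$-part of $R(x,q)$ thus lies in $L$. Subtracting the $X_k''$ terms gives
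$$\sum\kappa_k\langle X_k'x,q\rangle X_k'\in L\qquad(x\in E',\ q\in Q).$$
The functionals $X\mapsto\langle Xx,q\rangle$ span the dual of $P\wedge E'$. Hence $\sum\kappa_k(X_k')^2\in S^2L$, and $B|_{E'}\in\mathfrak b(L)$. ∎

Since $\mathfrak g$ is Berger, Lemmas 6 and 7 give
$$\mathfrak h\subset\mathfrak b(L)+\bigoplus_{i\le d}\mathfrak{so}(F_i).$$
Also $L=(L\cap\mathfrak s)\oplus\bigoplus\ell_i\wedge F_i$. Projecting to $\Lambda^2(E\cap U)$ shows that the $\mathfrak{so}(E)$-part of $\mathfrak s$ lies in $\mathfrak b(L\cap\mathfrak s)$. So $\mathfrak g$ has type III.

### 5.3. The case $z\notin\mathfrak g$

By Lemma 4(d), $\mathfrak h=\mathfrak k$. By Lemma 6, alternative (ii) holds for every $i\geq 1$. Thus $\mathfrak t\subset\mathfrak{gl}(P)\oplus\mathfrak n$. By (H),
$$[\hat{\mathfrak g},\hat{\mathfrak g}]\cap\mathbb Rz=0.\tag{5}$$

**Case 1: $P$ is irreducible.** Alternative (ii) is impossible, so $\mathfrak h=0$. Hence $\mathfrak r\subset\mathfrak{gl}(P)$ and $\mathfrak m\subset\mathfrak n$.

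The algebra $\mathfrak r$ contains an element with non-real eigenvalues. So the projection of $\mathfrak m$ to $P\wedge E$ is invariant under a complex structure $J$ of $P$. With $p_2=Jp_1$ and $X=p_1\wedge x_1+p_2\wedge x_2$, we have $[X,JX]=(|x_1|^2+|x_2|^2)z$. By (5) this projection is zero. Thus $E$ is invariant, and so $E=0$.

Now $\mathfrak g$ is isomorphic to its irreducible image in $\mathfrak{gl}(P)$. By Lemma 4(b,d) this image is not a line, so it is $\mathfrak{sl}(P)$, $\mathfrak{gl}(1,\mathbb C)$ or $\mathfrak{gl}(P)$. In the first case $\mathfrak g=[\mathfrak g,\mathfrak g]=\mathfrak{sl}(P)$. In the other two, $\delta\in\mathfrak r$, so $\mathfrak m=0$ by (5). We obtain item 2 of Theorem 1.

In the remaining cases $P$ is reducible. So (A) holds, and we take $\mathfrak r_P$ diagonal.

**Case 2: $\mathfrak m\subset\mathfrak n$ and $\mathfrak r_P\ne0$.** Then $\mathfrak g$ acts nontrivially on $P$. By Lemma 4(b,d), after renumbering, $p_1\wedge q_1\in\mathfrak r$. Its eigenspaces give
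$$\mathfrak m=p_1\wedge T_1\oplus p_2\wedge T_2,\qquad T_1\subset E\oplus\mathbb Rp_2,\quad T_2\subset E,$$
where $T_1,T_2$ are $\mathfrak r$-invariant and $p_1\wedge T_1\subset[\hat{\mathfrak g},\hat{\mathfrak g}]$. By (4) and (5), $p_2\notin T_1$ and $T_1\perp T_2$. So $\mathbb Rp_1\oplus T_1\oplus\mathbb Rq_1$ is a proper nondegenerate invariant subspace. This case does not occur.

**Case 3: $\mathfrak m\subset\mathfrak n$ and $\mathfrak r_P=0$.** Then $\mathfrak t\subset\mathfrak n$, and $[\mathfrak t,\mathfrak t]\subset\mathfrak s\cap\mathbb Rz=0$.

Let $R\in K(\mathfrak s)$. By pair symmetry, $R$ vanishes on $P\wedge V$ and on $\Lambda^2P^\perp$. By Lemma 4(d), its image is spanned by the elements
$$R(x,q_a)\equiv p_1\wedge T_{a1}x+p_2\wedge T_{a2}x\pmod{\mathbb Rz},\qquad x\in E,$$
where $T_{ab}\in\operatorname{End}E$. Pair symmetry gives $T_{ab}^*=T_{ba}$, and the Bianchi identity gives $T_{12}=T_{21}$. So all $T_{ab}$ are symmetric.

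Since $\mathfrak s$ is abelian, (4) gives $T_{a1}T_{b2}=T_{a2}T_{b1}$. Thus $T_{12}$ commutes with $T_{11}$ and $T_{22}$, and $T_{11}T_{22}=T_{12}^2$ is symmetric. So all $T_{ab}$ commute and have a common eigenbasis. For $x$ in this basis, $R(x,q_a)$ has the form $\ell\wedge w$ with $\ell\in P$ and $w\in P^\perp$.

By (3), such bivectors span $\mathfrak s$. The $\eta_i$ have the same form. By (4), the equality $[\mathfrak t,\mathfrak t]=0$ is the orthogonality condition of type II. So $\mathfrak g$ has type II.

**Case 4: $\mathfrak m\not\subset\mathfrak n$.** The image of $\mathfrak m$ in $\mathfrak{gl}(P)$ is a line of nilpotent elements. Choose the eigenbasis of $\mathfrak r_P$ so that this line is spanned by $N=p_1\wedge q_2$. Then $\mathfrak m=\mathbb R\nu\oplus(\mathfrak m\cap\mathfrak n)$ with $\mathbb R\nu$ invariant under $\mathfrak r$, where
$$\nu=p_1\wedge v+p_2\wedge e,\qquad v\in q_2+P^\perp,\quad e\in E.$$

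Let $Y\in\mathfrak m\cap\mathfrak n$ have $P\wedge E$-part $p_1\wedge x_1+p_2\wedge x_2$. Then $[[\nu,Y],Y]=-|x_2|^2z$, so $x_2=0$ by (5). Next $[\nu,Y]=-\langle e,x_1\rangle z$, so $x_1\perp e$. In particular $\mathfrak m\cap\mathfrak n\subset p_1\wedge P^\perp$. As $\ell_i\wedge F_i=[\mathfrak k_i,\mathfrak m]$, we may take all $\ell_i=p_1$.

We claim that $\mathfrak s^\circ\subset p_1\wedge V$. By (3), this implies that $\mathfrak g$ has type I. Note that $\mathfrak s\subset\mathfrak r_P\oplus\mathfrak m$. An element $\operatorname{diag}(a,b)\in\mathfrak{gl}(P)$ acts on $N$, $p_1\wedge E$, $p_2\wedge E$, $z$ with weights $a-b$, $a$, $b$, $a+b$.

*Suppose $e\ne0$.* Invariance of $\mathbb R\nu$ forces $a=2b$ on $\mathfrak r_P$. So $\mathfrak r_P\subset\mathbb RD$, where $D=2p_1\wedge q_1+p_2\wedge q_2$. Write $R\in K(\mathfrak s)$ as
$$R=c_1D^2+c_2D\cdot\nu+c_3\nu^2+D\cdot Y+\nu\cdot Y'+R',$$
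with $Y,Y'\in\mathfrak m\cap\mathfrak n$ and $R'\in S^2(\mathfrak m\cap\mathfrak n)$. Let $Y\equiv p_1\wedge x$ and $Y'\equiv p_1\wedge x'$ modulo $z$, with $x,x'\in E$. Equation (1) becomes
$$4c_1\,q_1\wedge q_2+c_2(2q_1\wedge e+v\wedge q_2)+2c_3\,v\wedge e+x\wedge q_2+x'\wedge e=0\quad\text{in }\Lambda^2(V/P).$$
The terms containing $q_1$ give $c_1=c_2=0$. Those containing $q_2$ then give $x=2c_3e$. Since $x,x'\perp e$, we get $c_3=0$ and $x=x'=0$. Thus $Y,Y'\in\mathbb Rz$, and so $R(P^\perp,V)\subset\mathfrak m\cap\mathfrak n$. Lemma 4(d) proves the claim.

*Suppose $e=0$.* Then $\mathfrak m\subset p_1\wedge p_1^\perp$, and the claim is clear if $\mathfrak r_P\subset\mathbb R\,p_1\wedge q_1$. Otherwise $\mathfrak r_P$ contains an element with $b\ne0$. The weights $a-b$, $a$, $a+b$ are then distinct, so $N\in\mathfrak m$.

The null plane $\operatorname{span}(p_1,q_2)$ is invariant under $\mathfrak r$ and $\mathfrak m$. Our choice of $P$ therefore implies $N\notin\mathfrak g$. Hence $[\mathfrak r_P,N]=0$, so $\mathfrak r_P=\mathbb R\delta$, and $\mathfrak m\cap\mathfrak n=[\delta,\mathfrak m\cap\mathfrak n]\subset\mathfrak g$.

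An element of $\mathfrak s$ with $\mathfrak{gl}(P)$-part $N$ would lie in $N+(\mathfrak m\cap\mathfrak n)$ and force $N\in\mathfrak g$. So the image of $\mathfrak s$ in $\mathbb R\delta\oplus\mathbb RN$ is zero or is spanned by one invertible element. Lemma 4(b,d) gives $\mathfrak s^\circ\subset\mathfrak m\cap\mathfrak n$, proving the claim.

Together with (DL), we have shown that **every weakly irreducible Berger subalgebra of $\mathfrak{so}(2,n)$ appears in Theorem 1.**

## 6. Construction of the metrics

**Proposition 8.** *Every wave extension $\mathfrak g$ of type I, II or III is the holonomy algebra of a real-analytic metric on a ball in $V$.*

*Proof.* Let $y$ be the position vector on $V$. We construct a $V$-valued coframe $\Theta$ and a $\mathfrak g$-valued one-form $\omega$ whose torsion $d\Theta+\omega\wedge\Theta$ vanishes. Then $\omega$ is the Levi-Civita connection of $\langle\Theta,\Theta\rangle$, and the holonomy algebra lies in $\mathfrak g$. The construction depends on small polynomial data, which we choose in Step 4.

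**Step 1: the base.** In types I and II put $\Theta^0=dy$ and $\omega^0=0$.

In type III take $Q\subset U$ and write $y=u^1q_1+u^2q_2+y'$ with $y'\in P^\perp$. Call a one-form *horizontal* if it is a combination of $du^1,du^2$ with arbitrary function coefficients. Call a two-form *negligible* if it is a $P$-valued multiple of $du^1\wedge du^2$.

Choose $X_\alpha\in L=\mathfrak s\cap(P\wedge E_U)$ such that the $\beta(X_\alpha)$ form a basis of $\mathfrak b(L)$. Let $a(u^1)$ be an $\mathfrak s$-valued polynomial. By the type III condition, the $\mathfrak{so}(E_U)$-part of its derivative $a'$ is $\sum b_\alpha(u^1)\beta(X_\alpha)$. Put
$$s=q_2+\int_0^{u^1}a\,q_1,\qquad\sigma=q_1du^1+s\,du^2,\qquad t_\alpha=\frac{b_\alpha}{\langle p_2,s\rangle},\qquad\varphi_\alpha=\langle X_\alpha y',\sigma\rangle,$$
and define
$$\Theta^0=\sigma+dy'+ay'\,du^2+\tfrac12\sum t_\alpha\varphi_\alpha\,X_\alpha y',$$
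$$\omega^0=a\,du^2+\sum t_\alpha\big(\varphi_\alpha X_\alpha+\tfrac12X_\alpha y'\wedge X_\alpha dy'\big).$$
Since $X_\alpha P^\perp\subset P$, the last term of $\omega^0$ is a one-form with values in $\Lambda^2P=\mathbb Rz$. So $\omega^0$ is $\mathfrak s$-valued.

We check that the torsion $\mathcal T^0$ of this pair is negligible. The terms without $t_\alpha$ contribute $a'y'\,du^1\wedge du^2$. On two vectors of $P^\perp$, all terms vanish.

Next evaluate on $h\in P^\perp$ and a coordinate vector $\partial_a=\partial/\partial u^a$, and put $v=\sigma(\partial_a)$. With $X=X_\alpha$, the coefficient of $t_\alpha$ is
$$\tfrac12\big(\langle Xh,v\rangle Xy'+\langle Xy',v\rangle Xh\big)-\langle Xy',v\rangle Xh+\tfrac12(Xy'\wedge Xh)v=0 .$$

Finally, modulo $P$,
$$\begin{aligned}\mathcal T^0(\partial_1,\partial_2)&\equiv a'y'+\sum t_\alpha\big(\langle X_\alpha y',q_1\rangle X_\alpha s-\langle X_\alpha y',s\rangle X_\alpha q_1\big)\\&\equiv a'y'-\sum b_\alpha\beta(X_\alpha)y'\equiv0 .\end{aligned}$$

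**Step 2: the waves.** This step adapts Galaev's use of weak curvature tensors in [10]. The index $j$ runs up to $d'$ in types I and II, and up to $d$ in type III.

Write $\langle\ell_j,\Theta^0\rangle=\rho_j\,d\tau_j$. In types I and II take $\tau_j=\langle\ell_j,y\rangle$ and $\rho_j=1$. In type III this form is $\langle\ell_j,\sigma\rangle$, a nowhere zero one-form in the two variables $u^1,u^2$. Near $0$, let $\tau_j$ be its first integral that agrees with $\langle\ell_j,y\rangle$ on a fixed transversal line through $0$.

For $j\le d$, let $x_j$ be the $F_j$-component of $y$. Choose a real polynomial $f_j(\tau_j)$, and a polynomial $\Pi_j(\tau_j)$ with values in the weak curvature tensors of $\mathfrak h_j$. Put
$$B_j=\Pi_j(x_j),\qquad\xi_j=\tfrac23B_jx_j,\qquad H_j=\lambda_j(B_j)\langle w_j,y\rangle+\tfrac12f_j\langle x_j,x_j\rangle .$$
The derivative of $\xi_j$ in $x_j$ is $h\mapsto\frac23(\Pi_j(h)x_j+\Pi_j(x_j)h)$. By the cyclic identity it equals $B_j+S_j$ with $S_j$ symmetric.

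For $j>d$, choose a polynomial $f_j(\tau_j)$ and put $H_j=\frac12f_j\langle w_j,y\rangle^2$. Set $F_j$, $x_j$, $B_j$, $\xi_j$ and $S_j$ equal to zero.

Let $G_j$ be the gradient of $H_j$ in $y$, with $\tau_j$ held fixed. Then $G_j\in\lambda_j(B_j)w_j+F_j$ for $j\le d$, and $G_j\in\mathbb Rw_j$ for $j>d$. So $B_j+\ell_j\wedge G_j\in\mathfrak g$. Define
$$\Theta=\Theta^0+\sum_j(\xi_j-H_j\ell_j)\,d\tau_j,$$
$$\omega^1=\omega^0+\sum_j\Big((B_j+\ell_j\wedge G_j)\,d\tau_j-\rho_j^{-1}\,\ell_j\wedge S_j\Theta_j\Big),$$
where $\Theta_j=dx_j+\xi_jd\tau_j$ is the $F_j$-component of $\Theta$. The form $\omega^1$ is $\mathfrak g$-valued, and $\langle\ell_j,\Theta\rangle=\rho_jd\tau_j$.

The $j$-th summand of $\Theta$ has differential
$$\big((B_j+S_j)dx_j-\langle G_j,dy\rangle\ell_j\big)\wedge d\tau_j .$$
Since $S_j$ is symmetric, the $j$-th summand of $\omega^1$, wedged with $\Theta$, gives
$$\big(-(B_j+S_j)dx_j+\langle G_j,\Theta\rangle\ell_j\big)\wedge d\tau_j .$$
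The form $\omega^0$ kills every $F_j$. Hence the torsion of $(\Theta,\omega^1)$ is
$$\mathcal T^0+\sum_j\big(\langle G_j,\Theta-dy\rangle\ell_j-H_j\,\omega^0\ell_j\big)\wedge d\tau_j.\tag{6}$$

**Step 3: removing the torsion.** In type I all $\tau_j$ coincide and $\Theta-dy$ is a multiple of $d\tau_j$. In type II we have $\langle G_j,\Theta-dy\rangle=\langle G_j,\xi_j\rangle d\tau_j$. In both cases (6) vanishes, and we put $\omega=\omega^1$.

In type III the forms $\Theta-dy$, $\omega^0\ell_j$ and $d\tau_j$ are horizontal, and $\omega^0\ell_j$ is $P$-valued. So (6) is negligible. With $\theta^a=\langle p_a,\sigma\rangle$, write it as $(c_1p_1+c_2p_2)\,\theta^1\wedge\theta^2$. Since $z\Theta=\theta^1p_2-\theta^2p_1$, the $\mathfrak g$-valued form
$$\omega=\omega^1+(c_1\theta^1+c_2\theta^2)z$$
has zero torsion.

**Step 4: the holonomy is all of $\mathfrak g$.** Multiply the data $a,f_j,\Pi_j$ by a parameter $\varepsilon$. On a fixed small ball, $\Theta$ and $\omega$ are analytic in $(y,\varepsilon)$ for small $\varepsilon$, and
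$$\Theta=dy+O(\varepsilon),\qquad\omega=\varepsilon\dot\omega+O(\varepsilon^2).$$
The curvature at $y$, transported to $0$ along the segment, is $\varepsilon\,d\dot\omega_y+O(\varepsilon^2)$. Suppose that finitely many values of $d\dot\omega$ form a basis of $\mathfrak g$. Then the corresponding transported curvatures also form a basis for small $\varepsilon\ne0$. By the Ambrose–Singer theorem, it therefore suffices to make the values of $d\dot\omega$ span $\mathfrak g$.

The form $\dot\omega$ is polynomial in $y$ and linear in the data. In computing it we may put $\tau_j=\langle\ell_j,y\rangle$ and $\rho_j=1$, and the sum in (6) is $O(\varepsilon^2)$. Each datum below, taken alone, gives a form $d\dot\omega$ whose coefficients are homogeneous of degree $k$.

- Take $a=(u^1)^{k+1}C$, with $C$ in a basis of $\mathfrak s$ containing $z$ (type III). At $y'=0$ we get $d\dot\omega(\partial_1,\partial_2)\equiv(k+1)(u^1)^kC$ modulo $z$. For $C=z$ this is an equality.
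- Take $f_j=\tau_j^k$ with $j>d$. Then $\dot\omega=\tau_j^k\langle w_j,y\rangle(\ell_j\wedge w_j)\,d\tau_j$, and the values of $d\dot\omega$ span $\mathbb R\,\ell_j\wedge w_j$.
- Take $f_j=\tau_j^k$ with $j\le d$. Then $\dot\omega=\tau_j^k(\ell_j\wedge x_j)\,d\tau_j$, and the values of $d\dot\omega$ span $\ell_j\wedge F_j$.
- Take $\Pi_j=\tau_j^k\Pi$, with $\Pi$ in a basis of the weak curvature tensors of $\mathfrak h_j$. Modulo $\ell_j\wedge F_j$, the values of $d\dot\omega$ span $\{\Pi(x)+\lambda_j(\Pi(x))\eta_j:x\in F_j\}$.

Each $\mathfrak h_j$ is Berger, so the elements $\Pi(x)$ span it. Thus all these values together span $\mathfrak g$.

Add all these data, using a different $k$ for each. The span of the values of a polynomial map on an open set contains the values of each of its homogeneous components. So the values of the resulting $d\dot\omega$ span $\mathfrak g$. ∎

**Proof of Theorem 1.** Necessity was proved in Sections 4 and 5, and Proposition 8 realizes item 3. The remaining algebras are known holonomy algebras.

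The algebras $\mathfrak{su}(1,m)$, including $\mathfrak{su}(1,1)=\mathfrak{sl}(2,\mathbb R)$, occur for Ricci-flat pseudo-Kähler metrics [3, 6]. The algebras $\mathfrak{so}(2,n)$ and $\mathfrak u(1,m)$ occur for real and complex space forms. The other four occur for the symmetric spaces
$$\frac{SO_0(1,m+2)}{SO_0(1,m)\times SO(2)},\qquad\frac{SL(3,\mathbb R)}{SO_0(1,2)},\qquad\frac{SO(3,\mathbb C)}{SO(2,\mathbb C)},\qquad\frac{SL(3,\mathbb R)}{GL(2,\mathbb R)}.\qquad∎$$

**Proof of Theorem 2.** By (2), a Berger algebra is a direct sum of weakly irreducible Berger algebras acting on orthogonal summands. Up to sign, each summand is Euclidean, Lorentzian, or of signature $(2,n')$ with $n'\ge2$. The first two kinds are realized by (L) and by [2, 10, 16]. The third kind appears in Theorem 1 and is therefore realized. Take the product metric. ∎

## 7. Weak irreducibility

In types I and II, let $S\subset U$ be the span of all $\ell_j$ and $w_j$.

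**Proposition 9.** *A wave extension is weakly irreducible exactly under the following conditions.*

- *Type I: $S^\perp\cap U\subset S$.*
- *Type II: $P+S=P^\perp\cap U$, and either $z\in\mathfrak t$ or there are at least three distinct lines $\mathbb R\ell_j$.*
- *Type III: $\mathfrak t$ preserves no nonzero positive definite subspace of $P^\perp\cap U$.*

*Proof.* A decomposable bivector preserving an orthogonal decomposition $V'\oplus V''$ lies in $\Lambda^2V'$ or in $\Lambda^2V''$. So if $\mathfrak g$ preserves the decomposition, each $\mathbb R\ell_i\oplus F_i$ lies in one summand. Hence nontrivial invariant orthogonal decompositions of $V$ correspond to nontrivial $\mathfrak t$-invariant orthogonal decompositions of $U$ in which each $\ell_i$ lies in a summand. In types I and II, this means that each $\operatorname{span}(\ell_j,w_j)$ lies in a summand.

In type III, $z\in\mathfrak t$ forces $P$ into one summand. The other summand is then positive definite and lies in $P^\perp$, which gives the criterion.

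In type I, $S$ lies in one summand. It lies in no proper nondegenerate subspace of $U$ exactly when $S^\perp\cap U$ is totally isotropic, that is, contained in $S$.

In type II, suppose first that $z\in\mathfrak t$ or that there are three distinct lines. Then $P+S$ lies in one summand, and the preceding argument applies to $P+S$.

Otherwise choose $p_1,p_2$ so that each $\ell_j$ is proportional to one of them. Let $S_a$ be spanned by $p_a$ and the corresponding $w_j$. Since $z\notin\mathfrak t$, we have $S_a=\mathbb Rp_a\oplus T_a$ with $T_a$ positive definite, and $T_1\perp T_2$. Choose $q_1\in U$ orthogonal to $T_1$ and $S_2$, with $\langle p_1,q_1\rangle=1$. Then $S_1\oplus\mathbb Rq_1$ and its orthogonal complement give a nontrivial decomposition of the required kind. ∎

## 8. The Lorentz–Kähler case

By Theorem 2, a subalgebra of $\mathfrak u(1,m+1)$ is a holonomy algebra if and only if it is Berger. Here is a family excluded by the classification theorem of [13] (Theorem 3.1 in the arXiv version).

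Let $E=\mathbb C^m$ with $m\ge1$, and extend its complex structure $J$ to $V$ by $Jp_1=p_2$, $Jq_1=q_2$. Put $D=p_1\wedge q_1+p_2\wedge q_2$ and
$$\mathfrak g=\mathbb RD\oplus\{p_1\wedge x+p_2\wedge Jx:x\in\mathbb R^m\}\oplus\mathbb Rz\subset\mathfrak u(1,m+1).$$
This is a weakly irreducible algebra of type III, so it is a holonomy algebra. It has dimension $m+2$, and $D$ has nonzero real eigenvalues. Every algebra in the list of [13] that contains such an element has dimension at least $2m+2$.

For $m=1$ the realization can be checked directly. On $\mathbb R^6$ with coordinates $t,s,x_1,x_2,v_1,v_2$, put
$$\theta^1=dt+t^2ds,\qquad\theta^2=ds,\qquad\epsilon^1=dx_1+t^3ds,\qquad\epsilon^2=dx_2,$$
$$\pi_a=dv_a-(2tv_a+3t^2x_a)\,ds\qquad(a=1,2).$$
Let $e_1,e_2=Je_1$ be an orthonormal basis of $E$, and let $X=p_1\wedge e_1+p_2\wedge e_2$. Consider the metric
$$2\pi_1\theta^1+2\pi_2\theta^2+(\epsilon^1)^2+(\epsilon^2)^2,$$
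with coframe $\Theta=\sum_a(\pi_ap_a+\epsilon^ae_a+\theta^aq_a)$. The equation $d\Theta+\omega\wedge\Theta=0$ holds for
$$\omega=(2tD+3t^2X)\,ds-\sum_a(2v_a+6tx_a)\,\theta^a\,z .$$
The curvature $\Omega$ satisfies
$$\Omega(\partial_{v_1},\partial_t)=-2z,\qquad\Omega(\partial_t,\partial_s)\equiv2D+6tX\pmod{\mathbb Rz}.$$
Parallel transport along the $t$-axis is trivial in this frame. Hence the holonomy algebra is exactly $\operatorname{span}(D,X,z)\subset\mathfrak u(1,2)$.
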